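\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{Corollary}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Th]{Definition}
\newtheorem{remark}[Th]{Remark}
\numberwithin{equation}{section}

\begin{document}

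\title[Torsion in the middle cohomology]{On the growth of torsion in the middle cohomology of compact arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cohomology of compact congruence quotients $\Gamma\bs\HH^{2n+1}$ defined by quadratic forms. Analytic torsion gives the growth of the alternating product of the orders of the cohomology groups, but for $n\ge3$ it does not show in which degree the growth occurs. For all but finitely many principal congruence subgroups, we prove that along rays of highest weights the middle group $H^{n+1}$ grows at least at the full expected rate. We also prove exponential growth of $H^{n+1}$ in the level.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y=\Gamma\bs\HH^{2n+1}$ be a compact arithmetic hyperbolic manifold and $M$ a $\Gamma$-lattice with finite cohomology groups. By the Cheeger--M\"uller theorem \cite{Mu}, the analytic torsion of $M$ computes the alternating product
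\[
\Theta(\Gamma,M):=\prod_{j=0}^{2n+1}|H^j(\Gamma,M)|^{(-1)^{j-n-1}} .
\]
The growth of $\Theta$ is known when $\Gamma$ shrinks \cite{BV} and when the highest weight of $M$ moves along a ray \cite{MM,MP1,MP2}. Fedosova \cite{Fe} extended the analytic side of the second result to orbifolds.

Bergeron and Venkatesh conjectured that all of the growth comes from the middle group $H^{n+1}$ \cite[Conjecture 1.3]{BV}, and the same is expected for rays; compare \cite{MP2}. From $\Theta$ one only learns that some $H^j$ with $j\equiv n+1 \pmod 2$ is large. For $n\le2$ the other degrees of this parity are $1$ and $2n+1$, where the cohomology can be estimated directly. For $n\ge3$ the degree has remained undetermined. The difficulty is pointed out after \cite[Theorem 1.4]{BV}, and it is also present in the non-compact case \cite{MR}.

Our goal is to show that the growth does occur in the middle degree. We work with the principal congruence subgroups $\Gamma(\fa)$ of the spin group of a quadratic form; see Subsection \ref{sub:groups}. We exclude a finite set of ideals $\fa$, depending only on the form, and call a group \emph{deep} if it has finite index in one of the remaining $\Gamma(\fa)$. The main result is the following.

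\begin{Th}\label{th:weight}
Let $\Gamma$ be deep and $Y=\Gamma\bs\HH^{2n+1}$. Let $M_m$ be $\Gamma$-lattices attached to a ray of highest weights $\tau(m)$ as in Definition \ref{def:ray}. Then there is $C>0$ such that for all $m\ge n+1$
\[
\log|H^{n+1}(\Gamma,M_m)|\ \ge\ \Big(\frac{n!}{2\pi^n}\vol(Y)\,m-C\Big)\rk M_m .
\]
\end{Th}

The main term is that of $\log\Theta(\Gamma,M_m)$. Thus Theorem \ref{th:weight} is the lower bound in the expected asymptotic formula for $|H^{n+1}(\Gamma,M_m)|$, with the expected constant, in every odd dimension.

There is a companion result for growing level. Let $c(M)>0$ be the growth rate predicted in \cite{BV}, and let $\kappa_n$ be the constant defined in Subsection \ref{sub:L2}. It depends only on $n$.

\begin{Th}\label{th:level}
Let $M$ be a strongly acyclic arithmetic module. Let $\Gamma_l$ be deep groups such that the injectivity radius of $Y_l=\Gamma_l\bs\HH^{2n+1}$ tends to infinity, for example $\Gamma_l=\Gamma(\fa_l)$ with the norm of $\fa_l$ tending to infinity. Then
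\[
\liminf_{l\to\infty}\frac{\log|H^{n+1}(\Gamma_l,M)|}{\vol(Y_l)}\ \ge\ c(M)-\kappa_n\rk M .
\]
The right hand side is positive unless all highest weights of $M$ are $(\frac12,\dots,\frac12,\pm\frac12)$. If $n\le3$, the term $\kappa_n\rk M$ can be omitted.
\end{Th}

So in dimension $7$ we obtain the conjectured lower bound exactly. In higher dimensions we obtain it up to a relative error that tends to zero along rays.

\begin{remark}
We do not prove the matching upper bound, nor that the other degrees are small. The proof needs embedded hypersurfaces, so it does not apply to groups with elliptic elements, only to their deep subgroups.
\end{remark}

Both theorems follow from one inequality, which involves no limit.

\begin{Th}\label{th:compare}
For every deep group $\Gamma$ and every strongly acyclic $\Gamma$-lattice $M$,
\[
\log|H^{n+1}(\Gamma,M)|\ \ge\ \log\Theta(\Gamma,M)-\kappa_n\vol(Y)\rk M .
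\]
If $n\le3$, then $|H^{n+1}(\Gamma,M)|\ge\Theta(\Gamma,M)$.
\end{Th}

Here is the plan of the proof. We pass to homology, where the middle degree is $n$, and place the trivial local system of some rank $k$ in a polynomial family $W$. The Reidemeister torsion of $M\otimes W$ is an alternating product of polynomials $\Delta_j$, and the value of $\Delta_j$ at the trivial point divides $|H_j(\Gamma,M)|^k$. It is therefore enough to control the $\Delta_j$ with $j\ne n$.

We build $W$ by regluing along totally geodesic hypersurfaces. Their rational homology with coefficients in $M$ lies in degree $n$ only, and this forces $\Delta_j$ to be a \emph{constant} for $j\ne n$. These constants can be evaluated anywhere in the family. By a theorem of Kielak, the family can be chosen to contain a curve along which $Y$ behaves like a bundle over the circle. There the alternating product of the constants is at most $\beta^{\rk M}$, with $\beta$ independent of $M$. Finally we bound $\beta$ by computing the analytic torsion of one test module.

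Several ingredients come from earlier work. Cutting along hypersurfaces to confine homology to the middle degree is a known device for $L^2$-Betti numbers \cite{OS}. Closest to our use of it is the work of Chen \cite{Ch}, who bounds the twisted $L^2$-Betti numbers of congruence manifolds by means of geodesic hypersurfaces. The embedding in a right-angled Artin group goes back to \cite{HW,BHW}. Virtual fibring over $\Q$ is due to Kielak \cite{Ki} and Fisher \cite{Fi}. The passage from cyclic covers to a Mahler measure is as in \cite{SW,BV}.

\subsection*{Structure of the article.}
Section \ref{sec:prelim} contains the notation and the known results on vanishing and on analytic torsion. In Section \ref{sec:deform} we study the torsion under deformation of the local system. In Section \ref{sec:main} we prove the three theorems. Four technical lemmas are postponed to Section \ref{sec:lemmas}.

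\section{Preliminaries}\label{sec:prelim}

In this section we define the groups and the modules, and recall what is known about their rational homology and about $\Theta$.

\subsection{Arithmetic groups.}\label{sub:groups}
Let $F$ be a totally real number field with ring of integers $\mathcal O_F$, and let $n\ge1$. Let $q$ be an anisotropic quadratic form on $F^{2n+2}$ that has signature $(2n+1,1)$ at one real place and is positive definite at the others. Inequalities in $F$ refer to the first place. We assume that the bilinear form with $\langle v,v\rangle=q(v)$ is integral on $L=\mathcal O_F^{2n+2}$. Put $\G=\operatorname{Res}_{F/\Q}\Spin(q)$. Then $\G(\R)$ is the product of $G=\Spin(2n+1,1)$ and a compact group.

Let $\Gamma(1)$ be the group of elements of $\G(\Q)$ that lie in the Clifford algebra of $L$. It is a cocompact lattice in $G$ and preserves $L$. For a nonzero ideal $\fa\subset\mathcal O_F$, let $\Gamma(\fa)$ be the normal subgroup of elements congruent to $1$ modulo $\fa$. It acts trivially on $L/\fa L$.

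An element $\gamma\ne1$ lies in only finitely many $\Gamma(\fa)$, and only finitely many conjugacy classes of $\Gamma(1)$ have translation length below a given bound. Hence almost all $\Gamma(\fa)$ are torsion-free, and their injectivity radius tends to infinity with the norm of $\fa$.

\begin{definition}
Let $S$ be the finite set of ideals given by Lemma \ref{lem:walls}. A group is \emph{deep} if it is a subgroup of finite index in $\Gamma(\fa)$ for some $\fa\notin S$.
\end{definition}

Deep groups are torsion-free. From now on $\Gamma$ is deep and $Y=\Gamma\bs\HH^{2n+1}$. The manifold $Y$ is closed and oriented, so $H^{2n+1-j}(\Gamma,M)\cong H_j(\Gamma,M)$. We use homology throughout.

\subsection{Representations.}
Let $V_\lambda$ be the irreducible representation of $G$ with highest weight $\lambda=(\lambda_1,\dots,\lambda_{n+1})$. Here $\lambda_1\ge\dots\ge\lambda_n\ge|\lambda_{n+1}|$, and the entries are all in $\Z$ or all in $\frac12+\Z$. Denote by $\lambda^\theta$ the weight obtained by changing the sign of $\lambda_{n+1}$. A \emph{$\Gamma$-lattice} is a $\Gamma$-module that is free of finite rank over $\Z$.

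\begin{definition}\label{def:acyclic}
A $\Gamma$-lattice $M$ is \emph{strongly acyclic} if
\begin{equation}\label{eq:decomp}
M\otimes\C\cong\bigoplus_\lambda V_\lambda\otimes U_\lambda ,
\end{equation}
where the $U_\lambda$ are nonzero unitary representations of $\Gamma$ and each $\lambda$ that occurs has $\lambda_{n+1}\ne0$. We call these $\lambda$ the highest weights of $M$.
\end{definition}

An \emph{arithmetic module} is a nonzero $\Gamma(1)$-stable lattice in a rational representation of $\G$. It always has a decomposition of the form \eqref{eq:decomp}, with $U_\lambda$ coming from the compact factor. The condition $\lambda_{n+1}\neq0$ is the criterion for strong acyclicity used in \cite{BV}.

For every $\lambda$ there is an arithmetic module whose highest weights are $\lambda$ and $\lambda^\theta$. Indeed, the tensor product of copies of $V_\lambda\oplus V_{\lambda^\theta}$ over the real places of $F$ has a Galois invariant character, so a multiple of it is defined over $\Q$.

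\begin{definition}\label{def:ray}
Fix integers $\tau_1\ge\dots\ge\tau_{n+1}\ge0$ and put $\tau(m)=(m+\tau_1,\dots,m+\tau_{n+1})$. For $m\ge1$, let $M_m$ be any strongly acyclic $\Gamma$-lattice whose highest weights lie in $\{\tau(m),\tau(m)^\theta\}$.
\end{definition}

\subsection{Vanishing of rational homology.}

\begin{Lemma}\label{lem:vanish}
Let $M$ be strongly acyclic.
\begin{enumerate}
\item[(a)] $H_*(Y;M\otimes U)=0$ for every finite-dimensional unitary representation $U$ of $\Gamma$.
\item[(b)] If $N\subset Y$ is a closed, co-oriented, totally geodesic hypersurface, then $H_j(N;M\otimes\Q)=0$ for $j\ne n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) is the vanishing theorem of Borel and Wallach for representations with $\lambda\ne\lambda^\theta$ \cite[VII.6.7]{BW}.

For (b), note that $\pi_1(N)$ is a cocompact lattice in $\Spin(2n,1)$. By the branching rule, each constituent $V_\mu$ of the restriction of $V_\lambda$ to this group satisfies
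\[
\lambda_1\ge\mu_1\ge\dots\ge\lambda_n\ge\mu_n\ge|\lambda_{n+1}|>0 .
\]
By Matsushima's formula \cite[VII, \S3]{BW}, the cohomology of $\pi_1(N)$ in $V_\mu\otimes U_\lambda$ is a sum of relative Lie algebra cohomology groups of representations $\pi\otimes V_\mu$ with $\pi$ unitary. By \cite[Theorems 5.5 and 5.6]{VZ}, a contributing $\pi$ is attached to a Levi subalgebra that is the sum of a compact algebra and $\mathfrak{so}(2a,1)$. The last $a$ entries of $\mu$ must then vanish, and the cohomology lies in the degrees $n\pm a$. Since $\mu_n>0$, we have $a=0$. Poincar\'e duality on $N$ gives the claim.
\end{proof}

\subsection{Reidemeister torsion.}\label{sub:RT}
Let $\cC$ be a finite acyclic complex of based vector spaces. The ranks of the boundary maps are determined by the dimensions of the $\cC_j$. One can split each basis into two parts so that the following submatrix $b_j$ of $\partial_{j+1}$ is square and invertible for every $j$: its rows are given by the first part of the basis of $\cC_j$, and its columns by the second part of the basis of $\cC_{j+1}$. We normalize the torsion as
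\begin{equation}\label{eq:minors}
\cT(\cC):=\prod_j(\det b_j)^{(-1)^{j-n}} .
\end{equation}
Up to sign it does not depend on the choices \cite[\S2]{Tu}. For a complex over a domain we take the torsion over the field of fractions.

Triangulate $Y$ and let $C_*$ be the chain complex of the universal cover. It is a complex of free right $\Z\Gamma$-modules, based by lifts of the simplices. Put $C_*(W)=C_*\otimes_{\Z\Gamma}W$. For strongly acyclic $M$ we have
\[
|\cT(C_*(M))|=\prod_j|H_j(\Gamma,M)|^{(-1)^{j-n}}=\Theta(\Gamma,M).
\]
We will often use that the rank of a matrix cannot increase under specialization. Thus, if the $j$-th homology of a finite free complex over a domain vanishes after specialization to a field, then it vanishes over the field of fractions.

\subsection{Analytic and $L^2$-torsion.}\label{sub:L2}
For $x_0>\dots>x_n>0$ put
\[
Q_i(z):=\prod_{l\ne i}\frac{z-x_l^2}{x_i^2-x_l^2},\qquad
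\Phi(x_0,\dots,x_n):=\sum_{i=0}^n\int_0^{x_i}Q_i(y^2)\,dy .
\]
For a weight with $\lambda_{n+1}\ne0$ take $x_i=|\lambda_{i+1}|+n-i$ and set
\[
\phi(\lambda):=\frac{n!}{2\pi^n}\,\Phi(x_0,\dots,x_n),\qquad
\kappa_n:=\phi(\tfrac12,\dots,\tfrac12).
\]
For $M$ as in \eqref{eq:decomp} put
\[
c(M):=\sum_\lambda\dim(V_\lambda\otimes U_\lambda)\,\phi(\lambda).
\]
Up to sign, $\vol(Y)c(M)$ is the logarithm of the $L^2$-torsion of $M\otimes\C$; see \cite[\S5]{BV} and \cite[\S5]{MP1}.

\begin{Proposition}\label{prop:analytic}\leavevmode
\begin{enumerate}
\item[(a)] Let $M$ be a strongly acyclic arithmetic module. If the injectivity radius of $Y_l=\Gamma_l\bs\HH^{2n+1}$ tends to infinity, then $\log\Theta(\Gamma_l,M)/\vol(Y_l)\to c(M)$.
\item[(b)] There is a constant $C_\Gamma$ such that
\[
|\log\Theta(\Gamma,M)-\vol(Y)c(M)|\le C_\Gamma\rk M
\]
for every strongly acyclic $M$ whose highest weights all satisfy $|\lambda_{n+1}|\ge n+1$.
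\end{enumerate}
\end{Proposition}

\begin{proof}
By \cite{Mu}, $\log\Theta$ is up to sign the logarithm of the analytic torsion. Part (a) is the limit theorem of Bergeron and Venkatesh; see \cite[\S4]{BV} and the remark following \cite[Theorem 1.4]{BV}.

For (b) it suffices to treat one summand $V_\lambda\otimes U$. We apply the Selberg trace formula as in \cite{MP1}; the unitary twist only multiplies the term of $\gamma$ by $\tr U(\gamma)$. The identity gives the $L^2$-torsion. The hyperbolic terms are evaluated by
\[
\int_0^\infty e^{-tx^2}\frac{e^{-\ell^2/4t}}{\sqrt{4\pi t}}\,\frac{dt}{t}=\frac{e^{-x\ell}}{\ell}.
\]
It follows that a conjugacy class of length $\ell$ contributes at most an absolute constant times
\[
\dim U\sum_{i=0}^n\dim\sigma_i\,\frac{e^{-(n+x_i)\ell}}{(1-e^{-\ell})^{2n}} .
\]
Here $\sigma_i$ is a representation of $\Spin(2n)$ that occurs in the $i$-th cohomology of the nilradical with coefficients in $V_\lambda$. Hence $\dim\sigma_i\le\binom{2n}{i}\dim V_\lambda$. There are $O(e^{2n\ell})$ classes of length at most $\ell$, and $x_i\ge n+1$. So the sum over all classes is $O(\dim V_\lambda\dim U)$.
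\end{proof}

\section{Torsion under deformation of the local system}\label{sec:deform}

In this section we compare $\Theta(\Gamma,M)$ with $|H_n(\Gamma,M)|$. The result is Corollary \ref{cor:beta}.

\subsection{Regluing along hypersurfaces.}\label{sub:reglue}
Let $N_1,\dots,N_r\subset Y$ be distinct, closed, connected, embedded, co-oriented, totally geodesic hypersurfaces. Consider the right-angled Artin group
\[
A:=\langle a_1,\dots,a_r\mid a_ia_l=a_la_i\text{ if }N_i\cap N_l\ne\emptyset\rangle .
\]
A generic loop in $Y$ determines a word in the letters $a_i^{\pm1}$, which lists its crossings with their signs. A small loop around a stratum of codimension two crosses pairwise intersecting hypersurfaces, each once in each direction, so its word is trivial. We therefore get a homomorphism $\Gamma\to A$. By Lemma \ref{lem:walls} we may choose the $N_i$ so that it is injective. We fix such a choice and regard $\Gamma$ as a subgroup of $A$.

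A representation $a_i\mapsto P_i$ of $A$ gives the local system on $Y$ that is trivial off the hypersurfaces and is glued by $P_i$ across $N_i$. Its restriction to $Y\setminus N_i$ does not involve $P_i$. The same holds for its restriction to $N_i$, which we may push off to one side.

\subsection{The end point of the deformation.}
For a homomorphism $\psi\colon B\to\Z$, the Novikov ring $\widehat{\Q B}^\psi$ consists of the formal sums $\sum c_bb$ that have, for each $c$, only finitely many terms with $\psi(b)\le c$. We use the following form of Kielak's theorem on residually finite rationally solvable (RFRS) groups.

\begin{Th}[{\cite[Theorem 5.2]{Ki}}]\label{th:kielak}
Let $A'$ be a finitely generated RFRS group. Let $C'_*$ be a finite complex of finitely generated free $\Q A'$-modules whose $L^2$-Betti numbers vanish. Then there are a subgroup $B\subset A'$ of finite index and a homomorphism $\psi\colon B\to\Z$ such that $C'_*\otimes_{\Q B}\widehat{\Q B}^{\pm\psi}$ is acyclic for both signs.
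\end{Th}

\begin{Proposition}\label{prop:fibred}
There are a rational number $\beta>0$ and a representation $\rho\colon A\to\GL_k(\Z[t^{\pm1}])$, by monomial matrices whose nonzero entries are powers of $t$, such that the following holds for every $\Gamma$-lattice $M$.
\begin{enumerate}
\item[(a)] The complex $C_*(M\otimes\rho)$ is acyclic over $\Q(t)$. The lowest coefficient of the Laurent expansion at $t=0$ of its torsion $\cT_M(t)$ is $\pm\beta^{\rk M}$.
\item[(b)] For every prime $p$, its homology over $\F_p(t)$ vanishes in the degrees $j\le1$ and $j\ge2n$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The $L^2$-Betti numbers of $Y$ vanish \cite{Do}, and this property is preserved by induction and by restriction to subgroups of finite index \cite{Lu}. The group $A$ has an RFRS subgroup $A'$ of finite index \cite{Ag}. Apply Theorem \ref{th:kielak} to $C_*\otimes_{\Z\Gamma}\Q A$, regarded as a complex over $\Q A'$. We obtain $B$ and $\psi$. Let $\rho$ be the representation of $A$ induced from the character $t^\psi$ of $B$, so that $k=[A:B]$.

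(a) The rule $b\mapsto b\,t^{\psi(b)}$ defines a ring homomorphism from $\widehat{\Q B}^\psi$ to the ring $\Q A((t))$ of Laurent series in a central variable $t$. A finite acyclic free complex is contractible, so it stays acyclic after this change of rings. Moreover,
\[
\Z A\otimes_{\Z B}\Q A((t))\longrightarrow\rho\otimes_{\Z[t^{\pm1}]}\Q A((t)),\qquad a\otimes x\mapsto(a\otimes1)\otimes ax,
\]
is an isomorphism of $A$-modules, where $A$ acts diagonally on the right hand side. Hence $C_*(\rho\otimes\Q A((t)))$ is acyclic. The $\Gamma$-module $\Q\Gamma((t))$ is a direct summand of $\Q A((t))$, compatibly with $t$. Therefore
\begin{equation}\label{eq:K}
C_*\big(\rho\otimes\Q\Gamma((t))\big)\ \text{ is acyclic.}
\end{equation}

This is a based free complex over the ring $\Q\Gamma((t))$. Its Whitehead torsion is represented by an invertible matrix $T$ over that ring. Letting $\Gamma$ act on $M$ turns the complex into $C_*(M\otimes\rho)\otimes\Q((t))$, and turns $T$ into a matrix $T_M$ over $\Q((t))$. So the latter complex is acyclic, and after replacing $T$ by $T^{-1}$ if necessary we have $\cT_M=\pm\det T_M$. Now (a) follows from Lemma \ref{lem:K1}.

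(b) By Mackey's formula, $\rho|_\Gamma$ is a sum of representations induced from characters $t^{\psi'}$ of subgroups $\Gamma'\subset\Gamma$ of finite index. By \eqref{eq:K} and Shapiro's lemma, $H_*(\Gamma',t^{\psi'}\otimes\Q\Gamma((t)))=0$. The series in the monomials $\gamma\,t^{\psi'(\gamma)}$, $\gamma\in\Gamma'$, form a direct summand of this $\Gamma'$-module, isomorphic to $\widehat{\Q\Gamma'}^{\psi'}$. So the Novikov homology of $\Gamma'$ vanishes for $\psi'$, and by the same argument for $-\psi'$. Vanishing in degree $0$ shows that $\psi'\ne0$. Vanishing in degree $1$ for both signs implies, by Sikorav's theorem \cite[\S3]{Ki}, that $\ker\psi'$ is finitely generated.

The group $H_j(\Gamma',M/pM\otimes t^{\psi'})$ is a finite sum of copies of $H_j(\ker\psi',M/pM)$. For $j\le1$ it is therefore finite, and it vanishes after tensoring with $\F_p(t)$. The dual of $\rho$ is obtained by substituting $t^{-1}$ for $t$. So the case $j\ge2n$ follows by Poincar\'e duality from the case $j\le1$ for the dual lattice.
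\end{proof}

\subsection{Deformation of the torsion.}
We join the trivial representation to $\rho$ by moving each generator along a straight line. Put
\[
P_i:=1+s_i(\rho(a_i)-1),\qquad h:=\prod_i\det P_i,\qquad R:=\Z[t^{\pm1},s_1,\dots,s_r,h^{-1}].
\]
If $a_i$ and $a_l$ commute, then so do $P_i$ and $P_l$. Hence $a_i\mapsto P_i$ is a representation $W$ of $A$ over the noetherian factorial ring $R$. There are two homomorphisms
\[
e_0,e_1\colon R\to\Z[t^{\pm1}],
\]
which fix $t$ and send all $s_i$ to $0$ and to $1$, respectively. They are well defined because $h$ goes to a unit in both cases. The first turns $W$ into the trivial representation of rank $k$, and the second turns it into $\rho$.

Let $M$ be strongly acyclic and $\cC=C_*(M\otimes W)$. By Lemma \ref{lem:vanish}(a), $\cC$ becomes rationally acyclic under $e_0$, so it is acyclic over the field of fractions of $R$. Let $\Delta_j\in R$ be the greatest common divisor of the minors of $\partial_{j+1}$ of size $\rk\partial_{j+1}$, as in Lemma \ref{lem:orders}. The next lemma is the main step of the proof.

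\begin{Lemma}\label{lem:constant}
For $j\ne n$, the element $\Delta_j$ is a positive integer times a unit of $R$.
\end{Lemma}

\begin{proof}
Fix $i$. Let $\K$ be the field of rational functions over $\Q$ in $t$ and the $s_l$ with $l\ne i$, and put $R'=\K[s_i,h^{-1}]$. This is a localization of $R$. Write $Z=Y\setminus N_i$. The sequence of the pair $(Y,Z)$ and the Thom isomorphism give an exact sequence
\begin{equation}\label{eq:MV}
H_j(N_i)\to H_j(Z)\to H_j(Y)\to H_{j-1}(N_i)
\end{equation}
with coefficients in $M\otimes W\otimes_RR'$.

On $Z$ and on $N_i$ the local system does not involve $s_i$. So $H_*(Z)$ and $H_*(N_i)$ arise from $\K$-vector spaces by extension of scalars, and they are free $R'$-modules. If we set $t=1$ and all $s_l=0$, the local system on $N_i$ becomes $k$ copies of $M$. By Lemma \ref{lem:vanish}(b), and since ranks cannot increase under specialization, we get $H_j(N_i)=0$. Now \eqref{eq:MV} shows that $H_j(Y)$ is a torsion-free $R'$-module. It is also a torsion module, because $\cC$ is acyclic over the field of fractions. Hence
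\[
H_j(\cC)\otimes_RR'=0 .
\]

Let $\pi$ be a prime factor of $\Delta_j$, represented by an irreducible polynomial in $\Z[t,s_1,\dots,s_r]$. If $\pi$ involved $s_i$, the local ring $R_{(\pi)}$ would contain $R'$. Then $H_j(\cC)_{(\pi)}=0$, contrary to Lemma \ref{lem:orders}(a). This holds for every $i$, so up to a unit $\Delta_j\in\Z[t]$. In particular $\Delta_j=e_0(\Delta_j)$. By Lemma \ref{lem:orders}(b) it divides, in $\Z[t^{\pm1}]$, a nonzero minor of a boundary matrix of $C_*(M)^k$. That minor is an integer, and the lemma follows.
\end{proof}

\begin{Th}\label{th:deform}
Let $M$ be strongly acyclic. There are a rational number $E>0$, a positive integer $D_n$ dividing $|H_n(\Gamma,M)|^k$, and a Laurent polynomial $\delta\in\Z[t^{\pm1}]$ such that
\begin{equation}\label{eq:two}
\Theta(\Gamma,M)^k=E\,D_n,\qquad \cT_M(t)=E\,\delta(t).
\end{equation}
If $n\le3$, then $E\le1$.
\end{Th}

\begin{proof}
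The greatest common divisor of the minors of size $\rk\partial_{j+1}$ in $C_*(M)^k$ is $|H_j(\Gamma,M)|^k$. By Lemma \ref{lem:orders}(b) we can therefore write $e_0(\Delta_j)=\pm t^{m_j}D_j$, where $D_j$ is a positive integer dividing $|H_j(\Gamma,M)|^k$. For $j\ne n$ we may take $\Delta_j=D_j$ by Lemma \ref{lem:constant}. Put
\[
E:=\prod_{j\ne n}D_j^{(-1)^{j-n}} .
\]
Lemma \ref{lem:orders}(b) applied to $e_0$ gives the first equality in \eqref{eq:two}. By Proposition \ref{prop:fibred}(a) it also applies to $e_1$. This gives the second equality, with $\delta$ equal to $e_1(\Delta_n)$ times a unit.

Suppose that a prime $p$ divides $D_j$ for some $j\ne n$. Then $p$ divides all minors of size $\rk\partial_{j+1}$ in $C_*(M\otimes\rho)$. So the rank of $\partial_{j+1}$ drops over $\F_p(t)$, and the homology over $\F_p(t)$ is nonzero in both degrees $j$ and $j+1$. By Proposition \ref{prop:fibred}(b) this requires $2\le j\le2n-2$. If $n\le3$, no $j\ne n$ in this range has the parity of $n$. Hence $E$ is the inverse of an integer.
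\end{proof}

\begin{Corollary}\label{cor:beta}
For every strongly acyclic $M$ we have $\cT_M\in\Q[t^{\pm1}]$ and
\[
\Theta(\Gamma,M)^k\le\beta^{\rk M}\,|H_n(\Gamma,M)|^k .
\]
If $n\le3$, then $\Theta(\Gamma,M)\le|H_n(\Gamma,M)|$.
\end{Corollary}

\begin{proof}
The lowest coefficient of $\delta$ is a nonzero integer, and by Proposition \ref{prop:fibred}(a) it equals $\pm\beta^{\rk M}/E$. So $E\le\beta^{\rk M}$. All claims now follow from Theorem \ref{th:deform}.
\end{proof}

\begin{remark}
The proof shows that $\beta^{\rk M}|H_n(\Gamma,M)|^k/\Theta(\Gamma,M)^k$ is an integer. So there is a finite set of primes, independent of $M$, outside of which the $p$-adic valuation of $|H_n(\Gamma,M)|$ is at least that of $\Theta(\Gamma,M)$.
\end{remark}

\section{Middle cohomology and $L^2$-torsion}\label{sec:main}

Corollary \ref{cor:beta} already suffices for Theorem \ref{th:weight}. For the other two theorems we need to know how $\beta$ depends on $\Gamma$. As $\beta$ does not depend on the module, we can estimate it with the smallest one available.

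\begin{Lemma}\label{lem:betabound}
We have $\log\beta\le k\,\kappa_n\vol(Y)$.
\end{Lemma}

\begin{proof}
Let $M'$ be an arithmetic module with highest weights $(\frac12,\dots,\frac12,\pm\frac12)$, so that $c(M')=\kappa_n\rk M'$. Let $\varepsilon>0$. By Proposition \ref{prop:analytic}(a) there is a normal subgroup $\Gamma'\subset\Gamma$ of finite index such that
\begin{equation}\label{eq:unif}
\log\Theta(\Gamma'',M')\le[\Gamma:\Gamma'']\vol(Y)\,(\kappa_n+\varepsilon)\rk M'
\end{equation}
for all subgroups $\Gamma''\subset\Gamma'$ of finite index. The lattice $M=M'\otimes\Z[\Gamma/\Gamma']$ is strongly acyclic.

For $|\zeta|=1$, the specialization $\rho_\zeta$ of $\rho$ at $t=\zeta$ is unitary. So $C_*(M\otimes\rho_\zeta)$ is acyclic by Lemma \ref{lem:vanish}(a), and by \eqref{eq:minors} its torsion is $\pm\cT_M(\zeta)$. In particular $\cT_M$ has no zero on the unit circle.

For $b\ge1$, the module $\rho/(t^b-1)\rho$ is a permutation module of rank $kb$. Its complexification is the sum of the $\rho_\zeta$ with $\zeta^b=1$. The change of basis involved does not affect the torsion, because $\chi(Y)=0$. Hence
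\[
\prod_{\zeta^b=1}|\cT_M(\zeta)|=\Theta\big(\Gamma,M'\otimes\Z[X]\big),
\]
where $X$ is a $\Gamma$-set with $kb[\Gamma:\Gamma']$ elements whose stabilizers lie in $\Gamma'$. We apply Shapiro's lemma and \eqref{eq:unif} to each orbit and obtain
\[
\frac1b\sum_{\zeta^b=1}\log|\cT_M(\zeta)|\le k\vol(Y)(\kappa_n+\varepsilon)\rk M .
\]
As $b\to\infty$, the left hand side tends to the mean of $\log|\cT_M|$ over the unit circle. By Corollary \ref{cor:beta}, $\cT_M$ is a Laurent polynomial. By Jensen's formula the mean is therefore at least the logarithm of the absolute value of the lowest coefficient, which is $\rk M\cdot\log\beta$. Divide by $\rk M$ and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:compare}]
Combine Corollary \ref{cor:beta} with Lemma \ref{lem:betabound}, and recall that $H_n(\Gamma,M)\cong H^{n+1}(\Gamma,M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weight}]
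For the weights $\tau(m)$ and $\tau(m)^\theta$ we have $x_i=m+O(1)$ and $|x_i-x_l|\ge1$ for $i\ne l$. So each $Q_i(y^2)$ is bounded on $[x_n,x_0]$, uniformly in $m$. Since $\sum_iQ_i=1$,
\[
\Phi(x_0,\dots,x_n)=x_n+\sum_{i=0}^n\int_{x_n}^{x_i}Q_i(y^2)\,dy=m+O(1).
\]
For $m\ge n+1$, Proposition \ref{prop:analytic}(b) now gives
\[
\log\Theta(\Gamma,M_m)=\frac{n!}{2\pi^n}\vol(Y)\,m\rk M_m+O(\rk M_m),
\]
and the claim follows from Theorem \ref{th:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:level}]
The constant $\kappa_n$ in Theorem \ref{th:compare} is the same for all $\Gamma_l$. So both inequalities follow from Proposition \ref{prop:analytic}(a).

Every weight with $\lambda_{n+1}\ne0$ has $x_i\ge n-i+\frac12$ for all $i$. Equality holds for all $i$ only if $\lambda=(\frac12,\dots,\frac12,\pm\frac12)$. By Lemma \ref{lem:monotone} every other weight has $\phi(\lambda)>\kappa_n$. If $M$ has such a weight, then $c(M)>\kappa_n\rk M$.
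\end{proof}

\section{Some technical lemmas}\label{sec:lemmas}

It remains to prove the four lemmas quoted above. The first is classical; compare \cite[\S4]{Tu}.

\begin{Lemma}\label{lem:orders}
Let $R$ be a noetherian factorial ring and $\cC$ a finite complex of based free $R$-modules of finite rank that is acyclic over the field of fractions. Let $\Delta_j$ be a greatest common divisor of the minors of $\partial_{j+1}$ of size $\rk\partial_{j+1}$, with $\Delta_j=1$ if the rank is zero.
\begin{enumerate}
\item[(a)] The exponent of a prime element $\pi$ in $\Delta_j$ is the length of $H_j(\cC)_{(\pi)}$.
\item[(b)] Let $e\colon R\to R'$ be a homomorphism to a domain such that $\cC\otimes_RR'$ is acyclic over the field of fractions. Then the boundary maps keep their ranks, and $e(\Delta_j)$ divides the minors of $e(\partial_{j+1})$ of size $\rk\partial_{j+1}$. Moreover, up to a unit of $R'$,
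\[
\cT(\cC\otimes_RR')=\prod_je(\Delta_j)^{(-1)^{j-n}} .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Over the discrete valuation ring $R_{(\pi)}$, the complex is a direct sum of two-term complexes of rank one. This proves (a). It also shows that $\cT(\cC)$ and $\prod_j\Delta_j^{(-1)^{j-n}}$ have the same valuation at every $\pi$, so they differ by a unit of $R$.

In (b) the ranks agree because they are determined by the ranks of the $\cC_j$, and the divisibility is clear. Choose submatrices $b_j$ as in \eqref{eq:minors} that are nonsingular after applying $e$. They compute both torsions. Write $\det b_j=\Delta_ju_j$ with $u_j\in R$. The alternating product of the $u_j$ is a unit of $R$, and all $e(u_j)$ are nonzero. Applying $e$ gives the formula.
\end{proof}

The second lemma is a version of the construction in \cite{BHW} that works for almost all ideals.

\begin{Lemma}\label{lem:walls}
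There is a finite set $S$ of ideals with the following property. If $\fa\notin S$ and $\Gamma\subset\Gamma(\fa)$ has finite index, then $\Gamma$ is torsion-free, and $Y$ contains hypersurfaces $N_1,\dots,N_r$ as in Subsection \ref{sub:reglue} for which $\Gamma\to A$ is injective.
\end{Lemma}

\begin{proof}
A vector $v\in L$ with $q(v)>0$ defines a co-oriented hyperplane $\Pi_v\subset\HH^{2n+1}$. Say that a hyperplane \emph{cuts} a geodesic segment of length $1$ if it separates the two hyperplanes perpendicular to the segment at its end points, and has positive distance from both. The perpendicular bisector cuts the segment, and the condition is open in the hyperplane and in the segment. The hyperplanes $\Pi_v$ are dense, and the space of segments is compact modulo $\Gamma(1)$. So there is a set $\cV=-\cV$, consisting of finitely many $\Gamma(1)$-orbits in $L$, such that every segment of length $1$ is cut by some $\Pi_v$ with $v\in\cV$. We may assume that proportional vectors in $\cV$ agree up to sign. We call these $\Pi_v$ \emph{walls}.

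The family of walls is locally finite. Indeed, the vectors of $\cV$ whose walls meet a given compact set are bounded at all real places. Call $v,w\in\cV$ \emph{near} if their walls have distance at most $1$. There are finitely many $\Gamma(1)$-orbits of near pairs, so their inner products form a finite set $\Sigma\subset\mathcal O_F$. Let $S$ consist of the ideals that contain a nonzero difference of two elements of $\Sigma$, together with those for which $\Gamma(\fa)$ has torsion.

Let $\fa\notin S$ and $\gamma,\gamma'\in\Gamma\subset\Gamma(\fa)$. Then $\langle\gamma v,\gamma'w\rangle\equiv\langle v,w\rangle$ modulo $\fa$. If both pairs are near, the two inner products are therefore equal. This has two consequences.
\begin{enumerate}
\item[(i)] If $\gamma v$ is near $v$, then $\langle\gamma v,v\rangle=q(v)$. Hence $q(\gamma v-v)=0$, and $\gamma v=v$ because $q$ is anisotropic. So the $\Gamma$-orbits of walls project to closed, embedded, co-oriented hypersurfaces $N_1,\dots,N_r$, and distinct lifts of one $N_i$ have distance greater than $1$.
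\item[(ii)] Distinct walls $\Pi_v,\Pi_w$ meet if and only if $\langle v,w\rangle^2<q(v)q(w)$. So if $i\ne l$ and $N_i$ meets $N_l$, then any lifts of them at distance at most $1$ meet.
\end{enumerate}

Let $\Pi,\Pi'$ be distinct lifts of $N_i$. Take the initial segment of length $1$ of their common perpendicular, starting on $\Pi$, and a wall $\Pi''$ that cuts it. Then $\Pi''$ separates $\Pi$ from $\Pi'$. It is disjoint from $\Pi$ and at distance at most $1$ from it. By (i) and (ii) it is a lift of some $N_l$ that is disjoint from $N_i$.

Now let $\gamma\in\Gamma$, $\gamma\ne1$. Replacing $\gamma$ by a power, we may assume that it has translation length greater than $1$. Represent it by a generic geodesic segment. The segment crosses at least one wall, and crosses each wall at most once. By the previous paragraph, between any two letters $a_i^{\pm1}$ of its word there is a letter that does not commute with $a_i$. A nonempty word with this property is nontrivial in $A$, by the normal form theorem for right-angled Artin groups \cite[\S2]{Cha}.
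\end{proof}

\begin{Lemma}\label{lem:K1}
Let $T$ be an invertible matrix over $\Q\Gamma((t))$. There is a rational number $\beta>0$ such that, for every $\Gamma$-lattice $M$, the lowest coefficient of $\det T_M\in\Q((t))$ is $\pm\beta^{\rk M}$.
\end{Lemma}

\begin{proof}
For fixed $M$, the lowest coefficient of $\det T_M$ defines a homomorphism $K_1(\Q\Gamma((t)))\to\Q^\times$. So it is enough to check generators. By the theorem of Pajitnov and Ranicki \cite{PR}, for any ring $\Lambda$ the group $K_1(\Lambda((t)))$ is generated by the classes of
\begin{enumerate}
\item[(1)] the matrices $te+1-e$, where $e$ is an idempotent matrix over $\Lambda$;
\item[(2)] the matrices $1-t^{-1}\nu$, where $\nu$ is a nilpotent matrix over $\Lambda$;
\item[(3)] the invertible matrices over $\Lambda[[t]]$.
\end{enumerate}
Take $\Lambda=\Q\Gamma$. In cases (1) and (2), $\det T_M$ is a power of $t$. In case (3) the lowest coefficient is $\det T(0)_M$, where $T(0)$ is invertible over $\Q\Gamma$.

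The group $\Gamma$ is torsion-free and word hyperbolic. The Farrell--Jones conjecture holds for such groups \cite{BLR}, and it implies that $K_1(\Q\Gamma)$ is generated by $\Q^\times$ and $\Gamma$. A scalar $u$ has determinant $u^{\rk M}$ on $M\otimes\Q$, and an element of $\Gamma$ has determinant $\pm1$.
\end{proof}

\begin{Lemma}\label{lem:monotone}
On the convex set $x_0>\dots>x_n>0$, all partial derivatives of $\Phi$ are positive.
\end{Lemma}

\begin{proof}
Put $z_i=x_i^2$ and fix an index $l$. The $Q_i$ are the Lagrange polynomials for the nodes $z_i$. Differentiating the interpolation conditions with respect to $z_l$ gives
\[
\frac{\partial Q_i}{\partial z_l}(z)=-Q_i'(z_l)\,Q_l(z),
\]
since both sides have degree at most $n$ and agree at the nodes. Let $g(z)=\int_0^{\sqrt z}Q_l(y^2)\,dy$ and $\omega=\prod_{i\ne l}(z_l-z_i)$. Then
\[
\frac{\partial\Phi}{\partial z_l}=g'(z_l)-\sum_ig(z_i)Q_i'(z_l)=\frac{\omega\,g^{(n+1)}(\xi)}{(n+1)!}
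\]
for some $\xi\in[z_n,z_0]$. The last equality is the error formula for the derivative of the interpolating polynomial at a node. We have
\[
\omega\,g(z)=\sum_{a=0}^n(-1)^{n-a}\,\epsilon_{n-a}\,\frac{z^{a+1/2}}{2a+1},
\]
where the $\epsilon_{n-a}>0$ are the elementary symmetric functions of the $z_i$ with $i\ne l$. The $(n+1)$-st derivative of $z^{a+1/2}$ has sign $(-1)^{n-a}$. So every term of $\omega\,g^{(n+1)}(\xi)$ is positive.
\end{proof}

\begin{thebibliography}{BHW}

\bibitem[Ag]{Ag} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem[BLR]{BLR} A. Bartels, W. L\"uck and H. Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008), 29--70.

\bibitem[BHW]{BHW} N. Bergeron, F. Haglund and D. T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011), 431--448.

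\bibitem[BV]{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013), 391--447.

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Cha]{Cha} R. Charney, \emph{An introduction to right-angled Artin groups}, Geom. Dedicata 125 (2007), 141--158.

\bibitem[Che]{Ch} J. G. Chen, \emph{On a twisted Singer conjecture}, arXiv:2607.25615.

\bibitem[Do]{Do} J. Dodziuk, \emph{$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. 77 (1979), 395--400.

\bibitem[Fe]{Fe} K. Fedosova, \emph{On the asymptotics of the analytic torsion for compact hyperbolic orbifolds}, arXiv:1511.04281.

\bibitem[Fi]{Fi} S. P. Fisher, \emph{Improved algebraic fibrings}, arXiv:2112.00397.

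\bibitem[HW]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem[Ki]{Ki} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020), 451--486.

\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[MM]{MM} S. Marshall and W. M\"uller, \emph{On the torsion in the cohomology of arithmetic hyperbolic $3$-manifolds}, Duke Math. J. 162 (2013), 863--888.

\bibitem[M\"u]{Mu} W. M\"uller, \emph{Analytic torsion and $R$-torsion for unimodular representations}, J. Amer. Math. Soc. 6 (1993), 721--753.

\bibitem[MP1]{MP1} W. M\"uller and J. Pfaff, \emph{On the asymptotics of the Ray--Singer analytic torsion for compact hyperbolic manifolds}, Int. Math. Res. Not. (2013), 2945--2983.

\bibitem[MP2]{MP2} W. M\"uller and J. Pfaff, \emph{On the growth of torsion in the cohomology of arithmetic groups}, Math. Ann. 359 (2014), 537--555.

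\bibitem[MR]{MR} W. M\"uller and F. Rochon, \emph{Exponential growth of torsion in the cohomology of arithmetic hyperbolic manifolds}, arXiv:1903.06207.

\bibitem[OS]{OS} B. Okun and K. Schreve, \emph{The $L^2$-(co)homology of groups with hierarchies}, Algebr. Geom. Topol. 16 (2016), 2549--2569.

\bibitem[PR]{PR} A. V. Pajitnov and A. A. Ranicki, \emph{The Whitehead group of the Novikov ring}, $K$-Theory 21 (2000), 325--365.

\bibitem[SW]{SW} D. S. Silver and S. G. Williams, \emph{Mahler measure, links and homology growth}, Topology 41 (2002), 979--991.

\bibitem[Tu]{Tu} V. Turaev, \emph{Introduction to combinatorial torsions}, Birkh\"auser, 2001.

\bibitem[VZ]{VZ} D. A. Vogan and G. J. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984), 51--90.

\end{thebibliography}

\end{document}
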